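# Exact values of Lyapunov exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the top Lyapunov exponent of a random product of finitely many invertible rational matrices can be prescribed exactly, even when the matrices generate a Zariski dense group. The values attained in dimension 20 include a real closed field that contains $\pi$ and is closed under $\exp$ and $\log$. Along an affine family of probability vectors, the exponent can be any rational polynomial, up to a positive factor. We also prove that no algorithm decides whether the exponent of such a family is negative. The proof builds a random product that computes its own exponent and cancels the difference from the prescribed value.

## 1 Introduction

Let $\mathcal A\subset \mathrm{GL}_d(\mathbb Q)$ be finite, and let $A_1,A_2,\ldots$ be independent samples from a probability vector $\mu$ on $\mathcal A$. By Furstenberg–Kesten [FK], the limit
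$$\lambda=\lim_{n\to\infty}\frac1n\log\|A_1\cdots A_n\|$$
is almost surely a constant, the *Lyapunov exponent*. We call $\mathcal A$ *Zariski dense* if it generates a Zariski dense subgroup of $\mathrm{GL}_d$. This rules out the algebraic degeneracies, such as commutativity or triangular form, that usually lie behind a formula for $\lambda$.

This article shows that exact values occur without any such degeneracy. For instance, there is a Zariski dense finite set of integer matrices whose uniformly random products satisfy
$$\|A_1\cdots A_n\|^{1/n}\longrightarrow N\qquad\text{almost surely, with $N$ an integer.}$$

### 1.1 Preliminaries

Kingman [Ki] singled out the calculation of such limits as the main unsolved problem of subadditive ergodic theory. Peres [Pe2, Question 3] asked for general algorithms that calculate Lyapunov exponents explicitly or, failing that, approximate them.

Approximation is well understood for positive matrices. Pollicott [Po] obtained rapid convergence from Fredholm determinants, and Alibabaei [Al] recently gave an algorithm whose work is polynomial in the number of digits. That paper is our starting point. We address the other half of the question, the exact value.

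Closed formulas are known for special continuous laws [CN, CTT] and for triangular matrices [Pi]. Explicit series are known when one matrix has rank one [LR]. We know of no earlier Zariski dense finite family of rational matrices, with $d\geq2$ and rational probabilities, whose exponent has been found in closed form.

On the negative side, Tsitsiklis–Blondel [TB] proved that the exponent cannot be approximated when singular matrices are allowed. Their argument rests on the undecidability of whether some product is zero, which is now known even in dimension two [QSDL]. It says nothing about invertible matrices. Undecidable questions about individual products of invertible matrices are known [BK]. To turn one into a question about the sign of $\lambda$, however, one must control the contribution of all the other products exactly.

### 1.2 Main results I

**Theorem 1.1.** *There is a real closed field $\mathbb F\subset\mathbb R$, containing $\pi$ and closed under $\exp$ and under $\log$ of positive elements, with the following property. For every $x\in\mathbb F$ there is a Zariski dense finite set $\mathcal A\subset\mathrm{GL}_{20}(\mathbb Q)$ whose Lyapunov exponent, for uniform probabilities, equals $x$.*

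For a Zariski dense family, $\lambda$ is real analytic on the open simplex of probability vectors [Pe1]. Its restrictions to affine slices can also be prescribed.

**Theorem 1.2.** *Let $x\in\mathbb F$ and $\mathcal P\in\mathbb Q[u_1,\ldots,u_k]$. There are a finite set $\mathcal A\subset\mathrm{GL}_{20}(\mathbb Q)$, a rational $t>0$, and a rational affine map $u\mapsto\mu_u$ from $[-1,1]^k$ to probability vectors on $\mathcal A$ with Zariski dense support, such that*
$$\lambda(\mu_u)=x+t\,\mathcal P(u)\qquad\text{for all }u\in[-1,1]^k.$$

### 1.3 Main results II

The random product tends to zero exponentially, almost surely, exactly when $\lambda<0$.

**Theorem 1.3.** *No algorithm, given a Zariski dense finite set $\mathcal A\subset\mathrm{GL}_{20}(\mathbb Q)$ with uniform probabilities, decides whether $\lambda<0$. This remains true under the promise that $\lambda\le0$.*

Thus, even for Zariski dense families of invertible matrices, no general method can calculate $\lambda$ in a form from which its sign can be read.

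The families we construct are very large and are not positive, and we have not tried to minimize the dimension. The theorems give no information about particular classical constants.

### 1.4 Roadmap

Section 2 gives examples. Section 3 introduces weighted machines and the numbers they produce. Section 4 constructs the matrices, together with a real number $X$ that can be controlled through the probabilities. Section 5 shows that $X$ can be made equal to a fixed small multiple of the value of any of our machines. Section 6 proves a formula
$$\lambda=\lambda_0+\kappa X+tH(X)$$
in which $\lambda_0$ and $H$ are themselves produced by machines. In Section 7 a machine solves this equation for $X$, which proves the main theorems. The appendices treat the field $\mathbb F$ and a general position lemma.

Several ingredients are borrowed. Garrabrant–Pak [GP] encoded stack automata in walks on products of free groups. We use the padding of Kambites [Ka], the tape reduction of Book–Greibach–Wegbreit [BGW], and digit extraction as in [BBP]. The expansion in Section 6 follows the analytic approach to contracting products in [Ru, Po, Al]. A machine that reads its own description is Kleene's device, used for tilings in [DRS]. Our machines resemble the Buffon machines of [FPS], and Theorem 1.1 is in the spirit of the realization of entropies by Hochman–Meyerovitch [HM].

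## 2 Examples

**Example 2.1.** Take $x=0$ in Theorem 1.1 and multiply the matrices by a common denominator $N$. This gives the integer family of the introduction. For comparison, we do not know whether Viswanath's growth rate $1.13198824\ldots$ for the random Fibonacci sequence [Vi] is irrational.

**Example 2.2.** The choices $x=\frac12\log2$, $x=1$ and $x=\log\pi$ give growth rates $e^\lambda=\sqrt2$, $e$ and $\pi$. Appendix A shows that $\mathbb F$ also contains $\zeta(k)$ for every integer $k\ge2$, and the Liouville number $\sum_{k\geq1}2^{-k!}$. All of these are Lyapunov exponents.

**Example 2.3.** With $x=0$ in Theorem 1.2, the product is almost surely exponentially stable precisely on $\{u:\mathcal P(u)<0\}$. So the stability region in a cube of parameters can be cut out by any rational polynomial.

## 3 Affordable numbers

Throughout, $L$ is an integer parameter and
$$T=2^L,\qquad t=2^{-T},\qquad K=2L^3 .$$
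All assertions are made for sufficiently large $L$. We write $\mathrm{poly}$ for a quantity bounded by $L^c$, with $c$ independent of $L$. Then $2^{\mathrm{poly}}\,t\to0$. Also, for fixed $C$,
$$(L+\log(n+1))^C\le(n+1)\,\mathrm{poly}\qquad(n\ge0).\tag{3.1}$$

### 3.1 Weighted machines

A *machine* is a nondeterministic automaton with a finite control, finitely many stacks over a finite alphabet, and a register holding a binary word, the *address*. A transition consists of a source state, a target state and, for each stack, one operation: push a specified symbol, pop a specified symbol, or idle.

The machine comes with a *table* $\vartheta_L$, which assigns to each binary word a rational number in $[-1,1]$, computable from $L$ and the word. Each state may carry one instruction, executed on leaving it:

- append a specified bit to the address;
- *look up*: multiply the weight of the run by $\vartheta_L(\text{address})$ and empty the register;
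- *pay*: multiply the weight of the run by $t$.

A run starts with weight $1$ and with the word $1^L$ on the first stack. It is *accepting* if it reaches the final state, which has no outgoing transitions, with the stacks and the register empty. The table affects the weights, but not which runs accept.

**Definition 3.1.** A machine is *solvent*, with exponent $c\in\mathbb N$, if every accepting run with $n$ payments has at most $(n+1)L^c$ steps and uses addresses of length at most $cL$. Its *value* is the sum of the weights of its accepting runs. A sequence $x=(x_L)$ is *affordable* if it is the value of a solvent machine. We let $\mathbb F$ be the set of real numbers that are affordable as constant sequences.

The accepting runs with $n$ payments have total absolute weight at most
$$2^{(n+1)\mathrm{poly}}\,t^n.\tag{3.2}$$
So the value converges absolutely, is bounded by $2^{\mathrm{poly}}$, and can be computed from $L$ to any precision.

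We also allow the instruction "multiply by $Y$", for a variable $Y$. The value $H(Y)$ of a solvent machine with this instruction is an *affordable series*. For $|Y|\le2^{\mathrm{poly}}$ the bound (3.2) persists, and $|H(Y)|,|H'(Y)|\le2^{\mathrm{poly}}$.

We describe machines as ordinary programs. Two stacks form a tape, and clearing the stacks costs no more than filling them. To *guess* an object is to sum over its possible values, and to *reject* is to discard the run. Tables of subroutines are merged by prefixing their addresses with tags.

A machine can multiply its weight by a positive integer $j$, held in binary, by guessing an integer in $[0,j)$. It can also multiply by $1/j$, as follows. It guesses $i\ge0$, pays $n=\lfloor i/T\rfloor$ times, and looks up $2^{-(i\bmod T)}$. It then rejects unless the binary digit of $1/j$ at $2^{-i}$ is $1$. That digit is found by modular exponentiation, so the subroutine takes
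$$O(n)+(L+\log j+\log(n+1))^{O(1)}\tag{3.3}$$
steps.

### 3.2 Closure properties

**Lemma 3.2.** *Let $x,y$ be affordable and let $H$ be an affordable series.*

(a) *The sequences $x+y$, $xy$ and $H(x)$ are affordable. So is every computable rational sequence bounded by $2^{\mathrm{poly}}$.*

(b) *If $|x|\le2^{\mathrm{poly}}t$, then $x/t$ is affordable.*

(c) *The equation $Z=y+tH(Z)$ has an affordable solution. It is the only solution bounded by $2^{\mathrm{poly}}$.*

(d) *If $|x|\ge2^{-\mathrm{poly}}$, then $1/x$ is affordable.*

(e) *Let $\zeta$ be a computable rational sequence with $|\zeta|\le\frac12$. Let $c_j=c_j(L)$ be rationals computable in time $(L+\log(j+1))^{O(1)}$. Then $\sum_{j\geq0}c_j\zeta^j$ is affordable.*

(f) *If $q$ is a computable positive rational sequence with $|\log q|\le2^{\mathrm{poly}}$, then $\log q$ is affordable.*

*Proof.* (a) Use a choice between two machines, their concatenation, and subroutine calls, respectively. For a rational sequence $r$ with $|r|\le2^{L^c}$, multiply by $2^{L^c}$ and look up $r/2^{L^c}$.

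(b) The runs without payment have a computable rational total weight $x_0$, and $|x_0|\le2^{\mathrm{poly}}t$ by (3.2). Produce $x_0/t$ by (a), and omit the first payment from all the other runs.

(c) Keep a unary counter of pending calls, initially $1$. While it is positive, decrease it and choose one of two actions. The first is to run the machine for $y$. The second is to pay once and run the machine for $H$, increasing the counter in place of each multiplication by $Y$.

A run with $n$ payments executes $H$ at most $n$ times. These executions take at most $2n\,\mathrm{poly}$ steps in total, and so create at most that many calls. The executions of $y$ therefore also take at most $(n+1)\mathrm{poly}$ steps. Thus the machine is solvent. By absolute convergence we may group its runs according to the first call, which gives $Z=y+tH(Z)$. Uniqueness follows from $t|H'|<1$.

(d) Compute a rational $r$ with $|1-rx|\le t$. Then $1/x$ solves $Z=r+t\cdot\frac{1-rx}{t}Z$, and (b) and (c) apply.

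(e) Guess $j$. Pay $\lfloor j/T\rfloor$ times, each time looking up $\zeta^T/t\in[-1,1]$. Look up $\zeta^{j\bmod T}$. Finally multiply by the numerator of $c_j$ and by the reciprocal of its denominator. Solvency follows from (3.1) and (3.3).

(f) Write $q=2^i(1-\zeta)$ with $0\le\zeta\le\frac12$, and apply (e) to $\log2$ and $\log(1-\zeta)$. ∎

## 4 Construction of the matrices

The matrices depend on a variable $z$. The random product uses $z=t$.

### 4.1 A representation of a free product

Let $\Gamma=\langle a,h\mid a^3=h^2=1\rangle$. Each $g\in\Gamma$ is either a power of $a$, in which case $|g|=0$, or has a unique normal form
$$g=a^{e_0}h\,a^{e_1}h\cdots h\,a^{e_N},\qquad |g|=N\ge1 .$$
Here the *boundary exponents* $e_0,e_N$ lie in $\mathbb Z/3$, and the *interior exponents* are $\pm1$. When $|g|=0$, we regard the exponent of $a$ as the only boundary exponent. Define
$$\rho_z(a)=\begin{pmatrix}0&-1\\1&-1\end{pmatrix},\qquad \rho_z(h)=\begin{pmatrix}0&z^{-1}\\ z&0\end{pmatrix}.$$
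Then $z\rho_z(ha^{\pm1})=\pm S_{\pm1}$, where
$$S_1=\begin{pmatrix}1&-1\\0&-z^2\end{pmatrix},\qquad S_{-1}=\begin{pmatrix}1&0\\ z^2&-z^2\end{pmatrix}.$$
Put $\xi_N=\eta_0=0$ and, for $1\le i<N$,
$$\begin{aligned}
\xi_i&=\frac{-z^2\xi_{i+1}}{1-\xi_{i+1}},&\eta_i&=-1-z^2\eta_{i-1}&&(e_i=1),\\
\xi_i&=z^2(1-\xi_{i+1}),&\eta_i&=\frac{-z^2\eta_{i-1}}{1+z^2\eta_{i-1}}&&(e_i=-1).
\end{aligned}\tag{4.1}$$
Following the first column, the first row and the determinant gives
$$S_{e_1}\cdots S_{e_{N-1}}=p\begin{pmatrix}1&\eta_{N-1}\\ \xi_1&\xi_1\eta_{N-1}+(-z^2)^{N-1}p^{-2}\end{pmatrix},\qquad p=\prod_{\substack{1\le i<N\\ e_i=1}}(1-\xi_{i+1}).\tag{4.2}$$
We write $p=p(g)$, and set $p(g)=1$ if $|g|=0$. It follows that
$$\rho_z(g)=\pm z^{-|g|}\,p(g)\,\hat\rho_z(g),\tag{4.3}$$
where the sign is the product of the interior exponents and $\hat\rho_z(g)$ is holomorphic at $z=0$. For $N\ge1$,
$$\hat\rho_0(g)=\rho(a^{e_0})\begin{pmatrix}0&1\\0&0\end{pmatrix}\rho(a^{e_N}).$$

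For $|z|\le\frac14$, induction gives $|\xi_i|\le\frac12$ and $|\eta_i|\le2$. Hence $|p(g)|\ge2^{-|g|}$, and $\hat\rho_z(g)$ is bounded there uniformly in $g$. Each step of (4.1) gains a factor $z^2$, so we also have:

> **(L)** Deleting all interior exponents except the first $r$ and the last $r$ does not change $\hat\rho_z(g)$ modulo $z^r$.

For $g=(g^{(1)},\ldots,g^{(4)})\in\Gamma^4$, let $\rho_z(g)$ and $\hat\rho_z(g)$ be the tensor products over the four coordinates. Put $|g|=\sum|g^{(j)}|$ and $p(g)=\prod p(g^{(j)})$, so that (4.3) still holds. The $16\times16$ matrices $\hat\rho_0(g)$ are nonzero and take finitely many values. They are scalar only for $g=1$.

### 4.2 Construction

Write $\mathbb Q^{20}=\mathbb Q^{16}\oplus\mathbb Q^4$, and set
$$\mathcal L=\{\hat\rho_0(g)\oplus0:g\in\Gamma^4\},\qquad J=I\oplus0\in\mathcal L.$$
The following lemma is proved in Appendix B.

**Lemma 4.1.** *There are bases $\psi_0,\ldots,\psi_{19}$ and $f_0,\ldots,f_{19}$ of $\mathbb Q^{20}$, with dual bases of rows $\psi_i^*$ and $\varphi_i$ respectively, such that:*

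(i) *the last four coordinates of $\varphi_0$ are $(2,1,0,0)$, and those of $\psi_0$ are $(1,1,1,1)$;*

(ii) *$\varphi_0J\psi_0=\varphi_0J\psi_1=\varphi_1J\psi_0=0$, while $\varphi_0J\psi_2$ and $\varphi_2J\psi_0$ are nonzero;*

(iii) *apart from $\varphi_0J\psi_0$, all numbers $\mathsf r\Lambda\tau$ with $\mathsf r\in\{\varphi_0,\psi_0^*,\psi_1^*\}$, $\Lambda\in\mathcal L$ and $\tau\in\{\psi_0,f_0,f_1\}$ are nonzero;*

(iv) *$\varphi_0\psi_i$ and $\psi_i^*f_0$ are nonzero for all $i$, and so are $\psi_0^*f_1$ and $\psi_1^*f_1$.*

Let $P_z$ have columns $\psi_0,\ \psi_1+z\psi_2,\ \psi_2,\ldots,\psi_{19}$. Let $Q_z$ have rows $\varphi_0,\ \varphi_1+z^2\varphi_2,\ \varphi_2,\ldots,\varphi_{19}$. Both have polynomial inverses. Using the first eighteen odd primes, define
$$\Delta_z=\mathrm{diag}(1,z^3,3z^6,5z^6,7z^6,\ldots),\qquad D=P_z\Delta_zP_z^{-1},\qquad E=Q_z^{-1}\Delta_zQ_z.$$

Let $\Sigma=\{a^iha^j:i,j\in\mathbb Z/3\}$. A *letter* is a triple
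$$\gamma=(\sigma,\delta,\varepsilon)\in(\Sigma^K)^4\times\mathbb Z/3\times\{\pm1\}^{\mathbb Z/3}.$$
Multiplying out the four words of $\sigma$ gives $g(\sigma)\in\Gamma^4$. Let $R_\gamma$ be the signed $3\times3$ permutation matrix with entry $\varepsilon_i$ at $(i,i+\delta)$, and put
$$G_\gamma=\rho_z(g(\sigma))\oplus z^3(1\oplus R_\gamma).$$

A *program* is a function $\omega:(\Sigma^K)^4\times(\mathbb Z/3)^2\to[-1,1]$. It determines the probabilities
$$\mu(D)=\mu(E)=\frac13,\qquad \mu(\gamma)=9^{-4K-1}\prod_{i\in\mathbb Z/3}\frac{1+\varepsilon_i\,\omega(\sigma,i,i+\delta)}2 .\tag{4.4}$$
The letters have total probability $\frac13$. The program biases only the signs $\varepsilon$, so $\sigma$ is always uniform. We write $\lambda(\omega)$ for the exponent of the matrices $D,E,G_\gamma$ at $z=t$ with these probabilities.

For a word $w$ of letters, let $g_w$, $R_w$, $G_w$ and $\mu(w)$ be the corresponding products. Let $\chi_w=\pm1$ be the nonzero entry in row $0$ of $R_w$. The *output* of the program is
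$$X(\omega)=\sum_{w\ne\varnothing,\ g_w=1}9^{-|w|}\mu(w)\chi_w\ \in[-1,1].$$
Put $\beta=9^{-4K-2}$ and $i_0=0$. Summing over the signs gives
$$X(\omega)=\sum_{\ell\ge1}\beta^\ell\sum_{g(\sigma_1)\cdots g(\sigma_\ell)=1}\ \sum_{i_1,\ldots,i_\ell}\ \prod_{k=1}^\ell\omega(\sigma_k,i_{k-1},i_k).\tag{4.5}$$

### 4.3 Intuition behind the construction

The sign $\chi_w$ sits in a block of size $t^{3|w|}$, so it normally has almost no effect on the growth. There is one exception. Suppose that $g_w=1$, and that $w$ has a long run of $E$'s on its left and a long run of $D$'s on its right. All larger terms then cancel, because $\varphi_0J\psi_0=0$, and the growth acquires the factor $2+\chi_w$. These events contribute a constant multiple of $X(\omega)$ to $\lambda$. By (4.5), $X(\omega)$ is a weighted count of computations.

Words that are not computations also contribute. However, a word of length $\ell$ feels the program only at order $t^\ell$ or smaller, while one step of a computation costs only $\beta=2^{-\mathrm{poly}}$. A machine can therefore afford to simulate these words and subtract their effect.

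### 4.4 Zariski density

**Lemma 4.2.** *At $z=t$, the set $\{qD,q'E\}$ is Zariski dense for all nonzero rationals $q,q'$.*

*Proof.* The last nineteen diagonal entries of $\Delta_t$ are multiplicatively independent. So the Zariski closure of $\langle D,E\rangle$ contains the torus $\mathrm{diag}(1,*,\ldots,*)$ in the basis $P_t$. The same argument for $E$ shows that its Lie algebra contains $I-f_0\varphi_0$.

By Lemma 4.1(iv) and the smallness of $t$, all off-diagonal entries of this matrix in the basis $P_t$ are nonzero. The torus acts on these entries by distinct nontrivial characters. Hence the Lie algebra contains every off-diagonal elementary matrix, and the closure contains $\mathrm{SL}_{20}$.

Scalars do not change commutators, so the closure of $\langle qD,q'E\rangle$ also contains $\mathrm{SL}_{20}$. Finally, the $3$-adic valuation of $\det(qD)$ is congruent to $1$ modulo $20$, so this determinant has infinite order. ∎

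## 5 Programming the output

**Proposition 5.1.** *Let $\mathsf M$ be a solvent machine with exponent $c$, table $\vartheta_L$ and value $Z$. There is a rational program $\omega$, computable from $L$, such that $X(\omega)=tZ$. It has the following properties.*

(a) *Each value $\omega(\sigma,i,j)$ is one of $0$, $1$, $\theta_0$, $\theta_1$, or an entry of $\vartheta_L$. The rationals $\theta_0,\theta_1\in[0,1]$ do not depend on the table. For each $\sigma$, at most one pair $(i,j)$ is assigned an alternative other than $0$.*

(b) *A fixed algorithm, given $L$, a description of $(\mathsf M,c)$ and the triple $(\sigma,i,j)$, determines which alternative holds, including the address of the table entry. It does not use the table. It takes at most $L^{c_0}$ steps, with $c_0$ an absolute constant.*

### 5.1 Stacks in free groups

A sequence of operations on an initially empty stack is *legal* if every pop finds its symbol on top and the stack ends empty. Let $\sharp$ be a new symbol. A *padding* of the sequence is obtained by the replacements
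$$\text{push }s\mapsto s\sharp,\qquad\text{idle}\mapsto\sharp,\qquad\text{pop }s\mapsto\sharp^{-k}s^{-1}\sharp,$$
followed by a final factor $\sharp^{-k}$. The exponents $k\ge0$ are chosen independently of one another. This is the construction of [Ka, Section 4]. We need a counting version, so we include a proof.

**Lemma 5.2.** *A legal sequence has exactly one padding that is trivial in the free group. Any other sequence has none.*

*Proof.* A trivial word admits a noncrossing matching of mutually inverse symbols. Suppose that some pair has its negative symbol on the left, and choose a shortest such pair.

If the pair is $\sharp^{-1}\cdots\sharp$, then the symbol after $\sharp^{-1}$ is negative. It lies inside the pair and is the left end of a shorter one. If the pair is $s^{-1}\cdots s$, then the symbol before $s$ is $\sharp$. It lies inside the pair and is the right end of a shorter one. Both cases contradict minimality.

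So a trivial padding is itself a legal sequence of pushes and pops over the enlarged alphabet. Erasing the symbols $\sharp^{\pm1}$ shows that the original sequence is legal. Each exponent is forced, since it must remove exactly the $\sharp$'s on top of the stack. Conversely, these exponents give a trivial padding of any legal sequence. ∎

### 5.2 Proof of Proposition 5.1

We transform $\mathsf M$ in three steps, each giving a bijection of accepting runs, and then define $\omega$. The finite control may now depend on $L$.

*Step 1: a clock.* Store the address, of length at most $cL$, in the control. Start with empty stacks and write $1^L$. Guess $n$. Push $(n+1)L^c$ credits on a new stack, one per step, and meanwhile push $n$ tickets on another. Then simulate $\mathsf M$, popping a credit at each step and a ticket at each payment. Finally pop the remaining credits. The length of an accepting run is now an affine function of its number $n$ of payments.

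*Step 2: three stacks.* Run the control without executing the stack operations, and record them on stack 1. Then verify the old stacks one at a time. For each of them, move the record to stack 2, and move it back while executing the relevant operations on stack 3. Bottom markers detect the ends of the record and check that stack 3 is emptied. Finally erase the record. The new length is an affine function of the old one.

*Step 3: padding.* Pad the operations on each of the three stacks. Each $\sharp^{-1}$ is a separate step. Before each transition, and at the end, these steps serve the stacks in the order $1,2,3$, while the control remembers the pending transition. One last step with trivial label leads to a new final state $s_{\mathrm f}$.

We obtain a finite graph whose edges are labelled by triples of elements of a free group. By Lemma 5.2, accepting runs correspond bijectively to paths from the initial state $s_0$ to $s_{\mathrm f}$ whose labels have trivial product. A run of length $N$ produces $3N$ symbols $\sharp$, so its path has length $4N+1$.

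*Step 4: the program.* Regard the states of the graph as further free generators. We use the following elements, in which the fourth coordinate checks that consecutive edges fit together.

| element | $(i,j)$ | value |
|---|---|---|
| $(1,1,1,\ s_0\sharp)$ | $(0,1)$ | $\theta_0$ |
| $(x_1,x_2,x_3,\ \sharp^{-1}s^{-1}\sharp\,s'\sharp)$, for an edge $s\to s'$ labelled $(x_1,x_2,x_3)$ | $(1,1)$ | weight of the edge |
| $(1,1,1,\ \sharp^{-1}s_{\mathrm f}^{-1}\sharp)$ | $(1,2)$ | $1$ |
| $(1,1,1,\ \sharp^{-1})$ | $(2,2)$ | $1$ |

The weight of an edge is the table entry for a look-up, $\theta_1$ for a payment, and $1$ otherwise.

We embed the free group in $\Gamma$ as follows. The commutator subgroup of $\Gamma$ is free on $aha^{-1}h$ and $a^{-1}hah$. Fix in it free generators $y_0,y_1,y_2$ of a subgroup of rank three. States and stack symbols are described by $O(L)$ bits, so we can give them and $\sharp$ distinct binary names of length $L^2$. Send the generator named $b_1b_2\cdots$ to the conjugate of $y_2$ by $y_{b_1}y_{b_2}\cdots$. These conjugates are free generators of the subgroup they generate.

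Each coordinate of an element in the table is now spelled by a canonical word in $\Sigma$ of even length $O(L^2)$. Extend it to length $K$ with copies of $hh$. This assigns one $\sigma$ to each element. Define $\omega(\sigma,i,j)$ by the table, and set $\omega=0$ elsewhere.

In a nonzero term of (4.5), the indices force the following order: one element from the first row, some from the second, and then possibly one from the third followed by some from the fourth. The fourth coordinate is therefore a padding. By Lemma 5.2, it is trivial exactly when the edges form a path from $s_0$ to $s_{\mathrm f}$, say of length $N'$, the third row occurs, and the fourth row occurs $N'+1$ times.

Thus (4.5) is a sum over the accepting runs of $\mathsf M$. A run with $n$ payments has
$$\ell=2N'+3=n_0+n_1n,$$
where the positive integers $n_0,n_1\le\mathrm{poly}$ do not depend on the run or on the table. Put
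$$\theta_0=t\beta^{-n_0},\qquad\theta_1=t\beta^{-n_1}.$$
Both are at most $2^{\mathrm{poly}}t\le1$, and $\beta^\ell\theta_0\theta_1^n=t\cdot t^n$. Hence $X(\omega)=tZ$.

Property (a) holds by construction. For (b), decode $\sigma$ and test whether it describes an element of the table. For large $L$, the description of $(\mathsf M,c)$ has at most $L$ bits and all names have $L^2$ bits. So the test takes polynomial time with an absolute exponent. We stop the algorithm after $L^{c_0}$ steps on every input. ∎

## 6 Expansion of the Lyapunov exponent

### 6.1 Overview

Put $\kappa=\frac12\log3$. In this section a machine may also use the *$\omega$-instruction*, which multiplies the weight by $\omega(\sigma,i,j)$ for a triple written on a stack.

**Proposition 6.1.** *There are an affordable sequence $\lambda_0$ and a solvent machine using the variable $Y$ and the $\omega$-instruction, both independent of $\omega$, with the following property. If $H_\omega(Y)$ denotes the value of the machine, then every program satisfies*
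$$\lambda(\omega)=\lambda_0+\kappa X(\omega)+tH_\omega\big(X(\omega)\big).$$

We first cut the product into pieces that are close to rank one and do not cancel against each other. This gives a convergent expansion in $z$. We then show that a machine can produce its terms of degree $r$ in time linear in $r$ and in the other payments it makes.

### 6.2 Cells

Cut a two-sided random sequence into maximal runs of $D$'s, of $E$'s, and of letters. Three consecutive runs $E^kwD^m$ with $g_w=1$ form a *resonance*. Distinct resonances are disjoint.

A *core* is a resonance, or a run $D^m$ or $E^k$ that belongs to no resonance. A *cell* is a core together with the run $w'$ of letters that follows it, where $w'$ may be empty. Almost surely, the sequence is a concatenation of cells.

For a core $D^m$ or $E^k$, put $v=0$ and let $\hat C$ be its matrix. Its value at $z=0$ is $\psi_0\psi_0^*$ or $f_0\varphi_0$, respectively.

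For a resonance with $|w|=\ell$, put
$$v=\min(3\ell,\ 3m+1,\ 3k+2),\qquad\hat C=z^{-v}E^kG_wD^m=Q_z^{-1}\Big[z^{-v}\Delta_z^k(Q_zG_wP_z)\Delta_z^m\Big]P_z^{-1}.$$
Here $G_w=J+z^{3\ell}(0\oplus1\oplus R_w)$. By Lemma 4.1(i) and (ii), the matrix in brackets contains the three *principal terms*
$$(2+\chi_w)z^{3\ell-v},\qquad(\varphi_0J\psi_2)z^{3m+1-v},\qquad(\varphi_2J\psi_0)z^{3k+2-v}\tag{6.1}$$
in positions $(0,0)$, $(0,1)$ and $(1,0)$.

The other terms coming from $J$ have degree at least one of $6m-v$, $6k-v$ and $3k+3m-v$. The other terms coming from $0\oplus1\oplus R_w$ have degree at least $3\ell+3\min(k,m)-v\ge3\ell-2$. Therefore:

> **(R)** Every nonprincipal term has degree at least $\min(k,m,\ell)$. The nonprincipal terms involving $R_w$ have degree at least $\ell$.

Moreover, a $k$-th power of one of the primes in $\Delta_z$ occurs only in terms of degree at least $k$, and likewise for $m$. So $\hat C$ is bounded on a fixed disc around $z=0$, uniformly over all cores.

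The three numbers defining $v$ differ modulo $3$. Hence $\hat C(0)$ is one of
$$(2+\chi_w)f_0\psi_0^*,\qquad(\varphi_0J\psi_2)f_0\psi_1^*,\qquad(\varphi_2J\psi_0)f_1\psi_0^*.$$
In every case, the image of $\hat C(0)$ is spanned by a vector $\tau\in\{\psi_0,f_0,f_1\}$. We call $\tau$ the *type* of the cell. Cells of type $\psi_0$ begin with $D$, and the others begin with $E$.

For the trailing run, put $\hat G=I$ if $w'$ is empty. Otherwise divide $G_{w'}$ by the scalar in (4.3):
$$\hat G=\hat\rho_z(g_{w'})\oplus\Big(\pm z^{3|w'|+|g_{w'}|}\,p(g_{w'})^{-1}(1\oplus R_{w'})\Big).\tag{6.2}$$
This matrix is also uniformly bounded near $z=0$.

We say that a cell *admits* the type $\tau'$ if a cell of that type can follow it. There are exactly two exclusions:

- $w'$ is empty, and the core ends with the matrix with which cells of type $\tau'$ begin;
- the core is $E^k$, the run $w'$ is nonempty with $g_{w'}=1$, and $\tau'=\psi_0$.

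If a cell of type $\tau$ admits $\tau'$, then Lemma 4.1(iii) and (iv) give
$$\hat C(0)\hat G(0)\tau'=\alpha\tau,$$
where $\alpha$ belongs to a fixed finite set of nonzero rationals.

### 6.3 A formula for the exponent

For each type $\tau$, choose an invertible rational matrix with first column $\tau$. Multiply it on the right by $\mathrm{diag}(1,z,\ldots,z)$, and call the result $U_\tau$. Then
$$W:=\alpha^{-1}U_\tau^{-1}\hat C\hat G\,U_{\tau'}=\begin{pmatrix}1+zW_{00}&zW_{01}\\ W_{10}&zW_{11}\end{pmatrix},$$
with diagonal blocks of sizes $1$ and $19$. The $W_{ij}$ are holomorphic and bounded on a disc $|z|\le z_0$, uniformly in the cell and in $L$. For $y\in\mathbb C^{19}$, define
$$d(y)=1+zW_{00}+zW_{01}y,\qquad F(y)=\frac{W_{10}+zW_{11}y}{d(y)}.\tag{6.3}$$
Thus $W\binom1y=d(y)\binom1{F(y)}$. After decreasing $z_0$, every $F$ maps a fixed ball around $0$ into itself with Lipschitz constant at most $\frac12$, and $|d-1|\le\frac12$ on that ball.

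For consecutive cells numbered $1,2,\ldots$, the limits
$$y_i=\lim_{n\to\infty}F_i\circ\cdots\circ F_n(0)$$
exist and are holomorphic in $z$. The backward orbit of any point of the ball approaches the $y_i$ geometrically, and the vectors $\binom1y$ with $y$ in the ball contain a basis. Hence, at $z=t$,
$$\log\|W_1\cdots W_n\|=\sum_{i=1}^n\log d_i(y_{i+1})+O(1).$$

Now restore the scalar factors, whose logarithms are integrable because run lengths are geometric. Let $\mathbf 1_{\mathrm{start}}$ indicate that a cell, numbered $1$, starts at position $1$. Birkhoff's theorem gives
$$\lambda(\omega)=\mathbb E\Big[\mathbf 1_{\mathrm{start}}\big(\log|\alpha|+(v-|g_{w'}|)\log t+\log p(g_{w'})\big)\Big]+\Phi(t),\tag{6.4}$$
where the first expectation refers to cell $1$ at $z=t$, and
$$\Phi(z)=\mathbb E\big[\mathbf 1_{\mathrm{start}}\log d_1(y_2)\big].$$
With the probabilities held fixed, $\Phi$ is holomorphic for $|z|<z_0$. Its Taylor coefficients can be computed under the expectation.

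Suppose that each of the cells $\mathfrak c_1,\ldots,\mathfrak c_n$ admits the type of the next, and that the last admits $\tau'$. The probability that these cells start at position $1$ and are followed by a cell of type $\tau'$ is
$$b(\tau_1)\,\mu(\mathfrak c_1)\cdots\mu(\mathfrak c_n)\,b'(\tau').\tag{6.5}$$
Here $\tau_1$ is the type of $\mathfrak c_1$, and $\mu(\mathfrak c)$ is the product of the probabilities of the matrices in $\mathfrak c$. The factors $b$ and $b'$ account for the past and the future:
$$b(f_0)=b(f_1)=\tfrac23,\qquad b(\psi_0)=\tfrac23-\tfrac13\sum_{w\neq\varnothing,\ g_w=1}\mu(w),$$
$$b'(\psi_0)=\tfrac13,\qquad b'(f_1)=\tfrac23\sum_{\substack{\text{resonances}\\ v=3k+2}}3^{-k-m}\mu(w),\qquad b'(f_0)=\tfrac13-b'(f_1).$$
None of these depends on $\omega$.

The first expectation in (6.4) involves the signs only through the factor $2+\chi_w$ of $\alpha$. This factor is present exactly for resonances with $k,m\ge\ell$, and
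$$\log(2+\chi_w)=\kappa+\kappa\chi_w.$$
The matrix before the resonance must differ from $E$, and the one after it must differ from $D$. So the term $\kappa\chi_w$ contributes
$$\kappa\Big(\frac23\Big)^2\sum_{w\neq\varnothing,\ g_w=1}\mu(w)\chi_w\Big(\sum_{k\ge|w|}3^{-k}\Big)^2=\kappa X(\omega).$$
Let $\lambda_0$ be the rest of that expectation. It does not depend on $\omega$, and
$$\lambda(\omega)=\lambda_0+\kappa X(\omega)+\Phi(t).\tag{6.6}$$

### 6.4 Sampling long runs

A solvent machine cannot write out a long random run one letter at a time. It can, however, sample the lengths that matter. The *outline* of a word $w$ is
$$\big(|w|,\ |g_w^{(1)}|,\ldots,|g_w^{(4)}|\big).$$

**Lemma 6.2.** *Given the outline, the four coordinates of $g_w$ are independent, and each is uniform among the elements of its length. A solvent subroutine, independent of $\omega$, guesses an outline in binary with weight equal to the sum of $\mu(w)$ over the words with that outline. Another guesses $k\ge1$ in binary with weight $3^{-k}$.*

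*Proof.* Given $|w|=\ell$, the coordinates are independent products of $K\ell$ uniform elements of $\Sigma$. Multiply a uniform element of length $N\ge1$ by a uniform element of $\Sigma$. By the normal form, the product is uniform of length $N-1$ with probability $\frac13$, and uniform of length $N+1$ otherwise. For $N=0$ it is uniform of length $1$. This proves the first assertion, and shows that each length follows a birth and death chain.

The words of length $\ell$ have total weight $3^{-\ell}$. We process $T$ letters at a time. For each such group, pay once and look up $(2/3)^T$, which gives the weight $3^{-T}$. Then guess the displacement of each chain over $KT$ steps and look up its probability. This probability depends only on the displacement and on $\min(N,KT)$, so its address has $O(L)$ bits.

Store $N$ as a unary quotient by $KT$ and a binary remainder. Each group then takes $\mathrm{poly}$ steps. Treat the last group, of fewer than $T$ letters, in the same way without paying. Finally convert to binary, which is within the time bound by (3.1). The subroutine for $k$ omits the chains. ∎

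By sampling the boundary exponents as well, a machine can tell whether $g_w=1$. In particular, all the numbers $b(\tau)$ and $b'(\tau)$ are affordable.

### 6.5 Expanding one cell

Consider a series $\Psi\in\mathbb Q[y][[z]]$ depending on stored data. Call it *expandable* if a fixed subroutine, which makes no payments and restores the data, has the following two properties. It writes monomials $z^ry^\nu$ in unary, and their weighted sum is $\Psi$. A run that writes $z^r$ has at most $(r+1)\mathrm{poly}$ steps.

Fixed polynomials are expandable. Expandability is preserved by sums, by products, and by $\Psi\mapsto(1-z\Psi)^{-1}$. If $z$ divides $\Psi$, it is also preserved by $\Psi\mapsto\Psi/z$: discard the runs of degree zero, and withhold the first $z$ in the others.

**Lemma 6.3.** *The series $(d-1)/z$ and the coordinates of $F$ are expandable from the following data:*

- *the run lengths and the exponents of $z$ that occur in $\hat C$ and (6.2), in binary;*
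- *the normal forms of the coordinates of $g_{w'}$, with a copy accessible from each end;*
- *the finitely many remaining choices: the kind of core, the types, $\alpha$, $R_w$, $R_{w'}$ and the sign in (6.2).*

*Proof.* By the closure properties, it suffices to treat the entries of $\hat C$ and $\hat G$.

An entry of $\hat C$ is a sum of boundedly many monomials. Their coefficients are constants from a finite set, multiplied by $k$-th and $m$-th powers of fixed primes. As noted after (R), the exponent of each such power is at most the degree of the monomial. So we can multiply by the primes one at a time.

For $\xi_i$ and $\eta_i$, expand (4.1) recursively, using geometric series and a stack of pending calls. Each call moves the head one place along the normal form and moves it back on return. Each call of $\xi_i$ in an accepting run writes $z^2$, and each subordinate call of $\eta_i$ is accompanied by $z^2$. The time is therefore linear in the degree written.

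Finally, $p^{-1}$ is expanded by a sweep along the normal form, at an extra cost $O(N)$. In (4.2) and (6.2) it occurs only with the factor $z^{2(N-1)}$ or $z^{|g_{w'}|}$, which covers this cost. ∎

The next lemma averages over the cell. Its main point is that the program affects long resonances only through the single number $X(\omega)$.

**Lemma 6.4.** *Let $\tau,\tau'$ be types and $r\ge0$. Let $\Psi$ stand for $F^\nu$, with $\nu$ a multi-index, or for $(1-d)^j$ with $j\le r$, in which case we put $\nu=0$. A fixed subroutine writes monomials $y^{\nu'}$ with $|\nu'|\le r$ whose weighted sum, at $Y=X(\omega)$, is the coefficient of $z^r$ in*
$$\sum_{\mathfrak c\text{ of type }\tau\text{ admitting }\tau'}\mu(\mathfrak c)\,\Psi_{\mathfrak c}(y).$$
*An accepting run with $n$ payments has at most $(r+|\nu|+n+1)\mathrm{poly}$ steps.*

*Proof.* Put $r_*=r+2$. Given the types, the coefficient for one cell depends only on $\hat C\hat G$ modulo $z^{r_*}$. We sample enough data to determine this matrix, and reject if the type is not $\tau$ or if $\tau'$ is not admitted. We then apply Lemma 6.3 to each factor of $\Psi$ and keep the runs of total degree $r$. In (6.3) each $y$ is accompanied by a $z$, so $|\nu'|\le r$.

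Guess the kind of core and whether $w'$ is empty. Sample the lengths of the runs of $D$'s and $E$'s by Lemma 6.2. Call a run of letters *short* if its length is less than $2r_*$, and *long* otherwise.

*Short runs.* Guess the letters one at a time, and produce the weights (4.4) with the $\omega$-instruction. Computing the normal forms and the other data takes $r_*\,\mathrm{poly}$ steps.

*A long trailing run $w'$.* The second block of (6.2) vanishes modulo $z^{r_*}$, so we drop it. Sample the outline and the boundary exponents. In each coordinate, sample also the first and last $r_*$ interior exponents, or all of them if there are at most $2r_*$. These exponents are independent and uniform by Lemma 6.2. By (L), we may delete the others.

*A long run $w$ in a resonance.* By (R), we may drop the nonprincipal terms involving $R_w$. Fix the trailing data. The coefficient, multiplied by the indicator of the conditions on the types, then has the form
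$$\Psi^+(k,m,\ell)+\chi_w\Psi^-(k,m,\ell).$$
A machine produces $\Psi^+$ or $\Psi^-$ by guessing $\chi=\pm1$ with weight $\frac12$ or $\frac\chi2$, respectively. The contribution of $\Psi^+$ needs only the outline of $w$ and the event $g_w=1$, which Lemma 6.2 supplies.

Consider $\Psi^-$. If $\min(k,m)<\ell-r_*$, then $3\ell-v\ge r_*$. The sign is then invisible modulo $z^{r_*}$, and $\Psi^-=0$. Otherwise $k,m,\ell\ge r_*$, and by (R) only the principal terms survive. These terms and the type depend only on $\chi_w$, $k-\ell$ and $m-\ell$. We may therefore shift $\ell$ to $2r_*$, and the contribution of $\Psi^-$ equals
$$\Big(X(\omega)-\sum_{\substack{0<|w|<2r_*\\ g_w=1}}9^{-|w|}\mu(w)\chi_w\Big)\cdot9^{2r_*}\sum_{k,m\ge1}3^{-k-m}\,\Psi^-(k,m,2r_*).$$
Use $Y$ for $X(\omega)$, produce the sum over short words letter by letter, and sample $k,m$ by Lemma 6.2.

In every case, sampling and preparing the data take $(r+n+1)\mathrm{poly}$ steps. The expansion takes $(r+|\nu|+1)\mathrm{poly}$ steps. ∎

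### 6.6 Proof of Proposition 6.1

By (6.6), it remains to produce $\lambda_0$ and $\Phi(t)/t$.

*The term $\lambda_0$.* We use (6.5) with one cell. Guess the kind of core and $\tau'$, and sample the run lengths, outlines and boundary exponents. These determine the type, whether $\tau'$ is admitted, the integer $v-|g_{w'}|$, and $\alpha$ apart from the factor $2+\chi_w$. The numbers $b$, $b'$, $\kappa$, $\log t=-T\log2$ and the finitely many other logarithms are affordable. This handles all terms except $\log p(g_{w'})$.

For one coordinate, of length $N$, (4.2) and Lemma 6.2 give
$$\mathbb E\log p=-\frac12\sum_{i=0}^{N-2}\ \sum_{j\ge1}\frac1j\,\mathbb E\big[(\xi^{(i)})^j\big].$$
Here $\xi^{(i)}$ is obtained from (4.1) with $i$ independent uniform signs. Guess $i$ in binary, and guess $r\ge j\ge1$. The coefficient of $z^r$ depends only on the first $\min(i,r)$ signs. Sample these, expand as in Lemma 6.3, keep degree $r$, multiply by $-1/(2j)$, and pay $r$ times. The resulting machine is solvent, so $\lambda_0$ is affordable.

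*The term $\Phi(t)$.* Expand
$$\log d_1=-\sum_{j\ge1}\frac{(1-d_1)^j}{j}$$
into monomials $z^{r_1}y_2^{\nu_2}$. If $\nu_2\ne0$, substitute $y_2=F_2(y_3)$ and expand $F_2^{\nu_2}$ into monomials $z^{r_2}y_3^{\nu_3}$. Continue until some $\nu_{i+1}$ is zero. Since $|\nu_{i+1}|\le r_i$, every stage except the last has $r_i\ge1$. So this procedure computes each Taylor coefficient from finitely many cells, and we can average using (6.5).

The machine follows the same procedure.

1. Guess $\tau_1$ and $j\geq1$, and multiply by $-b(\tau_1)/j$.
2. At stage $i$, guess $\tau_{i+1}$ and $r_i\ge0$, where $r_1\ge j$. Apply Lemma 6.4 to obtain $\nu_{i+1}$, and pay $r_i$ times.
3. If $\nu_{i+1}=0$, multiply by $b'(\tau_{i+1})$ and stop. Otherwise go to the next stage.

The number of stages is at most $1+\sum r_i$, and $\sum|\nu_i|\le\sum r_i$. Summing the time bounds of Lemma 6.4 and using (3.3) shows that the machine is solvent. Its value at $Y=X(\omega)$ converges absolutely, and grouping by $\sum r_i$ identifies it with $\Phi(t)$. Since $r_1\ge1$, we may omit one payment, and we call the resulting value $H_\omega(Y)$. ∎

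## 7 Completion of the proofs of the main theorems

**Theorem 7.1.** *Let $x=(x_L)$ be affordable. For all large $L$, one can compute from $L$ a Zariski dense finite subset of $\mathrm{GL}_{20}(\mathbb Q)$ whose exponent, for uniform probabilities, is $x_L$.*

*Proof.* Compute a positive rational $q$ with $|x-\lambda_0-\log q|\le t$. By Lemma 3.2,
$$y=\frac{x-\lambda_0-\log q}{\kappa t}$$
is affordable. For an arbitrary program $\omega$, consider the equation
$$X_*=ty-t\kappa^{-1}H_\omega(X_*).\tag{7.1}$$
The constructions in Lemma 3.2(a) and (c) work unchanged in the presence of the $\omega$-instruction. They give a solution $X_*$ of (7.1), and a solvent machine $\mathsf M_0$ with value
$$y-\kappa^{-1}H_\omega(X_*)=X_*/t.$$
The machine, its table and its time bound do not depend on $\omega$.

We now remove the $\omega$-instruction. Reserve new table addresses for two numbers $\theta_0,\theta_1$ and for a string of $L$ bits. A machine reads a bit of this string by guessing it and looking up an entry, which is $1$ for the correct guess and $0$ for the other. Fix $c_1$ such that the old and the reserved addresses have length at most $c_1L$, and let the table vanish on longer addresses.

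Replace each $\omega$-instruction in $\mathsf M_0$ by the following subroutine.

1. Read the reserved string, and interpret it as a description of a machine and an exponent.
2. Run the algorithm of Proposition 5.1(b) on this description and the requested triple.
3. Multiply by the value it names, looking it up when necessary. Reject if it names nothing, or names an address longer than $c_1L$.

This defines an ordinary machine $\mathsf M$. The subroutine takes $\mathrm{poly}$ steps whatever the reserved entries are, so $\mathsf M$ is solvent with some exponent $c$.

Only now do we fill the reserved entries. We store a description of $(\mathsf M,c)$, which fits in $L$ bits for large $L$. We also store the numbers $\theta_0,\theta_1$ that Proposition 5.1 associates with $(\mathsf M,c,L)$. None of these data depends on the table, so the definition is not circular.

Let $\omega$ be the program that Proposition 5.1 assigns to $\mathsf M$ with this table. The subroutine then multiplies by exactly $\omega(\sigma,i,j)$. Hence $\mathsf M$ has the value of $\mathsf M_0$ for this $\omega$, and $X(\omega)=X_*$. Proposition 6.1 and (7.1) give
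$$\lambda(\omega)=\lambda_0+\kappa X_*+tH_\omega(X_*)=\lambda_0+\kappa ty=x-\log q.$$
Multiplying all the matrices by $q$ makes the exponent equal to $x$.

Finally, the probabilities are rational. We make them uniform by repeating matrices and dropping those of probability zero. We then multiply the matrices in the resulting list by positive rationals with product $1$, chosen so that the matrices become distinct. The exponent does not change, and the set is Zariski dense by Lemma 4.2. All these steps are effective. ∎

*Proof of Theorem 1.1.* Apply Theorem 7.1 to a constant sequence. The stated properties of $\mathbb F$ are proved in Appendix A. ∎

*Proof of Theorem 1.2.* In the proof of Theorem 7.1, reserve further table entries for $u_1,\ldots,u_k$, and replace $y$ by $y+\mathcal P(u)/\kappa$. The machine, its other table entries and the threshold on $L$ do not depend on $u$. All the identities remain valid for real entries $u_i\in[-1,1]$. After multiplication by $q$, the exponent is $x+t\mathcal P(u)$.

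By Proposition 5.1, each value of $\omega$ is either independent of $u$ or equal to some $u_i$, and at most one factor in (4.4) depends on $u$. So the probabilities are rational affine functions of $u$. The matrices $qD$ and $qE$ always have probability $\frac13$, so the support is Zariski dense. ∎

*Proof of Theorem 1.3.* Fix a standard numbering of Turing machines. Put
$$x_L=\begin{cases}-2^{-2^s}&\text{if machine number $L$ halts on the empty input after exactly $s$ steps,}\\ 0&\text{if it never halts.}\end{cases}$$
Then $x_L=\sum_jc_j2^{-j}$, where $c_j=-1$ if $j=2^s$ and the machine halts at step $s$, and $c_j=0$ otherwise. Computing $c_j$ requires simulating at most $\log_2j$ steps. So $(x_L)$ is affordable by Lemma 3.2(e).

For all but finitely many $L$, Theorem 7.1 computes a Zariski dense family with exponent $x_L\le0$. This exponent is negative exactly when machine number $L$ halts. An algorithm as in the statement would therefore decide the halting problem. ∎

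## Appendix A. The field $\mathbb F$

By Lemma 3.2(a) and (d), $\mathbb F$ is a field, and its elements are computable reals. By Lemma 3.2(e), it contains every number whose $j$-th binary digit can be computed in time polynomial in $\log j$, such as $\sum_k2^{-k!}$.

*Real roots.* Let $x\in\mathbb R$ be algebraic over $\mathbb F$, with minimal polynomial $\mathcal P$. It is a simple root, and hence a computable real. Compute a rational $r$ with $|x-r|\le t$. Then $Z=(x-r)/t$ is a bounded solution of
$$Z=-\frac{\mathcal P(r)}{t\,\mathcal P'(r)}-t\sum_{j\ge2}\frac{\mathcal P^{(j)}(r)}{j!\,\mathcal P'(r)}\,t^{j-2}Z^j.$$
Lemma 3.2(a)–(d) shows that $Z$ is affordable, so $x\in\mathbb F$. Thus $\mathbb F$ is real closed.

*Logarithms and exponentials.* We have $\log(1+tY)=tY+t^2H_0(Y)$, where
$$H_0(Y)=\sum_{j\ge2}\frac{(-1)^{j+1}}j\,t^{j-2}Y^j$$
is an affordable series.

For positive $x\in\mathbb F$, write $x=r(1+tZ)$ with $r$ a computable rational and $|Z|\le1$. Then $Z$ is affordable by Lemma 3.2(b). Hence so is $\log x=\log r+tZ+t^2H_0(Z)$.

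For any $x\in\mathbb F$, write $e^x=r(1+tZ)$ in the same way. Then
$$Z=\frac{x-\log r}t-tH_0(Z),$$
and Lemma 3.2(c) gives $e^x\in\mathbb F$.

*Integrals.* Consider a quotient of polynomials with rational coefficients whose denominator has no zero on $[0,1]^k$. We claim that its integral over this cube lies in $\mathbb F$.

After subdividing and rescaling the cube, we may assume that the denominator is $1-\mathcal R$, where the absolute values of the coefficients of $\mathcal R$ sum to at most $\frac12$. Then
$$\frac1{1-\mathcal R}=\Big(\sum_{i<T}\mathcal R^i\Big)\sum_{n\ge0}t^n\big(\mathcal R^T/t\big)^n.$$
The coefficients of $\frac12\sum_{i<T}\mathcal R^i$ and of $\mathcal R^T/t$ lie in $[-1,1]$ and are indexed by $O(L)$ bits, so they fit in a table.

Guess $n$ and pay $n$ times. Choose one monomial from the numerator and one from each factor, multiplying by its coefficient. Add the exponents in binary, which takes $(n+1)\mathrm{poly}$ steps in total. Integrating the resulting monomial multiplies the weight by $k$ reciprocals of integers, which (3.3) allows. This proves the claim.

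In particular, $\mathbb F$ contains
$$\pi=\int_0^1\frac{4\,du}{1+u^2},\qquad \zeta(k)=\frac1{1-2^{1-k}}\int_{[0,1]^k}\frac{du_1\cdots du_k}{1+u_1\cdots u_k}\quad(k\ge2).$$

## Appendix B. Proof of Lemma 4.1

Below, *generic* means rational and outside finitely many proper algebraic subsets.

Choose $\psi_0$ as in (i), with its first sixteen coordinates forming a nonzero vector that is not an eigenvector of any nonscalar $\hat\rho_0(g)$. Then $\Lambda\psi_0\notin\mathbb Q\,J\psi_0$ for $\Lambda\in\mathcal L\setminus\{J\}$. Choose $\varphi_0$ generic subject to (i) and $\varphi_0J\psi_0=0$. Then $\varphi_0\Lambda\psi_0\ne0$ for $\Lambda\ne J$, and $\varphi_0\psi_0=3$.

Each row $\varphi_0\Lambda$ is nonzero and has its last four coordinates equal to zero, so it is not a multiple of $\varphi_0$. Choose $f_0,f_1$ generic subject to $\varphi_0f_0=1$ and $\varphi_0f_1=0$. Then (iii) holds for $\mathsf r=\varphi_0$, and $\psi_0,J\psi_0,f_0,f_1$ are linearly independent.

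None of the vectors $\Lambda\tau$, $f_0$, $f_1$ is a multiple of $\psi_0$. Choose $\psi_0^*,\psi_1^*$ generic subject to $\psi_0^*\psi_0=1$ and $\psi_1^*\psi_0=0$. This gives the rest of (iii), and $\psi_i^*f_j\ne0$ for $i,j\in\{0,1\}$. It also makes $\varphi_0,\varphi_0J,\psi_0^*,\psi_1^*$ linearly independent.

Choose $\psi_1$ generic subject to $\psi_0^*\psi_1=\varphi_0J\psi_1=0$ and $\psi_1^*\psi_1=1$. Then $\varphi_0\psi_1\ne0$ and $f_0\notin\mathrm{Span}(\psi_0,\psi_1)$. The rows $\varphi_0$ and $\varphi_0J$ are nonzero on $V=\ker\psi_0^*\cap\ker\psi_1^*$, and $f_0$ has a nonzero component in $V$. A generic basis $\psi_2,\ldots,\psi_{19}$ of $V$ therefore gives (iv) and $\varphi_0J\psi_2\ne0$.

Finally, choose $\varphi_1$ with $\varphi_1f_0=\varphi_1J\psi_0=0$ and $\varphi_1f_1=1$. Choose a basis $\varphi_2,\ldots,\varphi_{19}$ of the annihilator of $\{f_0,f_1\}$ with $\varphi_2J\psi_0\ne0$. The basis dual to $(\varphi_i)$ extends $f_0,f_1$, and (ii) holds. ∎
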